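\documentclass[reqno,11pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\J{\mathcal{J}}
\def\N{\mathcal{N}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\Q{\mathcal{Q}}
\def\H{\mathcal{H}}
\def\F{\mathcal{F}}
\def\jv{\langle v\rangle}

\begin{document}
\title[Shock profiles of arbitrary strength]{Boltzmann shock profiles of arbitrary strength for soft, hard and long-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caflisch's justification of the compressible Euler limit of the Boltzmann equation, and the estimates of the pseudo-inverse $\mathcal L^{-1}$ on which it rests, apply only while the Euler flow is smooth. At a shock, the Hilbert expansion must be replaced by a travelling wave. Caflisch and Nicolaenko constructed this wave for shocks of small amplitude, and later constructions have kept that restriction. In this paper we remove it for all collision kernels $|v-v_*|^\gamma b(\cos\theta)$ with $-3<\gamma\le 1$ and finite momentum transfer. This covers the whole of Grad's cutoff class, and every inverse power potential $r^{-a}$, $a>1$, without cutoff. At each Mach number greater than one we obtain a positive weak solution which has all velocity moments and converges strongly to the two Rankine--Hugoniot Maxwellians. The main new tool is an anisotropic Povzner inequality. It controls all moments by the momentum flux across the shock, even when the mean free path grows with the speed. As an application, every planar entropy shock of the monatomic Euler equations is a hydrodynamic limit of Boltzmann solutions for each of these kernels.
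\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Boltzmann collision operator}

For a velocity distribution $F\ge0$ on $\R^3$, the collision operator is
\begin{equation}
Q(F,F)(v)=\iint_{\R^3\times\Sp}(F'F'_*-FF_*)\,B\d\sigma\d v_* .
\end{equation}
Here $\d\sigma$ is the uniform probability measure, and $F_*,F',F'_*$ are the values of $F$ at $v_*,v',v'_*$, where
\[
w=v-v_*,\qquad v'=\frac{v+v_*+|w|\sigma}2,\qquad v'_*=\frac{v+v_*-|w|\sigma}2,\qquad \cos\theta=\frac{w\cdot\sigma}{|w|}.
\]
Our only assumption on the kernel is
\begin{equation}\label{B}
B=|w|^\gamma b(\cos\theta),\qquad -3<\gamma\le1,\qquad b\ge0,\qquad 0<\bar b:=\int_{\Sp}b\sin^2\theta\d\sigma<\infty .
\end{equation}
Since $F'F'_*$ is even in $\sigma$, we may take $b=0$ for $\theta>\pi/2$. Grad's cutoff kernels \cite{Grad} correspond to bounded $b$. The potential $r^{-a}$ without cutoff has $\gamma=1-4/a$ and $b\sim\theta^{-2-2/a}$, so it satisfies \eqref{B} for all $a>1$.

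Put $[\varphi]=\varphi'+\varphi'_*-\varphi-\varphi_*$ and $\jv=(1+|v|^2)^{1/2}$. The weak form of $Q$ and the entropy production are
\begin{align}
\Q(F;\varphi)&=\frac14\iiint B\,(FF_*-F'F'_*)\,[\varphi]\d\sigma\d v_*\d v,\label{weak}\\
D(F)&=\frac14\iiint B\,(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}\d\sigma\d v_*\d v .
\end{align}

We write $v=(v_1,v_\perp)$, and call a function \emph{axisymmetric} if it is invariant under rotations of $v_\perp$. The fluxes of mass, momentum and energy are
\[
\J(F)=(j,P,E)=\int_{\R^3}v_1\big(1,v_1,\tfrac12|v|^2\big)F\d v .
\]
The axisymmetric Maxwellians
\[
M_{[\rho,u,T]}=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{(v_1-u)^2+|v_\perp|^2}{2T}\Big)
\]
have flux $(\rho u,\rho(u^2+T),\frac12\rho u(u^2+5T))$. If
\begin{equation}\label{range}
j>0,\qquad P>0,\qquad \tfrac12P^2<jE<\tfrac{25}{32}P^2,
\end{equation}
exactly two of them have flux $(j,P,E)$. Their velocities are $u=(5P\pm\sqrt{25P^2-32jE})/(8j)$. The faster one, $M_-$, is supersonic: $u_->\sqrt{5T_-/3}$. The slower one, $M_+$, is subsonic and has the larger specific entropy $\mathfrak s=\log(T^{3/2}/\rho)$. Every supersonic Maxwellian has a flux satisfying \eqref{range}. Thus the pairs $(M_-,M_+)$ are precisely the stationary entropy shocks of the Euler equations with flow from left to right.

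\subsection{Motivations and existence results for shock profiles}

In Caflisch's proof of the Euler limit \cite{C80}, each term of the Hilbert expansion is found by inverting the linearized collision operator $\mathcal L$ at a local Maxwellian. Jiang, Luo and Tang \cite{JLT} proved pointwise decay estimates for $\mathcal L^{-1}$, and for these terms, for cutoff kernels in the range $-3<\gamma\le1$. Their bounds depend on derivatives of the Euler solution, so they are lost when a shock forms. Inside a shock the gas is not close to any Maxwellian. In the frame of the shock, its leading order description is a solution of
\begin{equation}\label{profile}
v_1\partial_xF=Q(F,F)\quad\text{on }\R\times\R^3,\qquad F(\pm\infty,\cdot)=M_\pm .
\end{equation}

Problem \eqref{profile} has been solved when $M_+$ is close to $M_-$. This was done by Nicolaenko and Thurber \cite{NT} for hard spheres, and by Caflisch and Nicolaenko \cite{CN} for cutoff hard potentials. For hard spheres, Liu and Yu \cite{LY} proved positivity, and M\'etivier and Zumbrun \cite{MZ} sharpened the localization in velocity. More recently, Wynter \cite{W} treated hard potentials without cutoff, and Albritton, Bedrossian and Novack \cite{ABN} treated the Landau equation. Duan, Li and Zhang \cite{DLZ} reached the full cutoff range $-3<\gamma\le1$, for binary mixtures. All these results are perturbative.

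Profiles of large amplitude are known for the Navier--Stokes equations \cite{Gi} and for model kinetic equations \cite{C79,Go}. For the Boltzmann equation, their existence and description is the \emph{structure problem}. It is singled out as a fundamental open question in \cite{Z}; see also \cite{ABN}.

We solve the existence part of this problem in the class of weak solutions. As the kernels may be very singular, we use Villani's formulation \cite{V98}.

\begin{definition}\label{def}
Let $\Omega=\R^3$ if $\gamma>-2$, and $\Omega=\R^3\setminus\{0\}$ if $\gamma\le-2$. A locally integrable function $F\ge0$ is a weak solution of $v_1\partial_xF=Q(F,F)$ if, for every $\varphi\in C_c^\infty(\R\times\Omega)$, the integrand in \eqref{weak} is absolutely integrable in $(x,v,v_*,\sigma)$ and
\[
\iint v_1F\,\partial_x\varphi\d v\d x+\int\Q(F;\varphi)\d x=0 .
\]
\end{definition}

\begin{theorem}[Shock profiles at every Mach number]\label{Thm1}
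Let $B$ satisfy \eqref{B}. Let $M_-$ be any supersonic Maxwellian as above, and let $M_+$ be the subsonic Maxwellian with the same flux $(j,P,E)$. Then $v_1\partial_xF=Q(F,F)$ has an axisymmetric weak solution $F$, positive almost everywhere, with the following properties.
\begin{enumerate}
\item[(i)] $\J(F(x,\cdot))=(j,P,E)$ for a.e. $x$, and $\int_\R D(F)\d x\le j(\mathfrak s_+-\mathfrak s_-)$.
\item[(ii)] For every $k\ge0$,
\[
\sup_{a\in\R}\int_a^{a+1}\!\!\int\jv^kF\d v\d x<\infty,\qquad
\lim_{a\to\pm\infty}\int_a^{a+1}\!\!\int\jv^k|F-M_\pm|\d v\d x=0 .
\]
\item[(iii)] If $b$ is integrable and $\gamma\ge0$, the gain and loss terms are locally integrable on $\{v\ne0\}$. In that case $F(\cdot,v)$ is locally absolutely continuous for a.e. $v$, and the equation holds almost everywhere.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\gamma\le-2$ the test functions avoid the single velocity $v=0$. Since $F$ is a function and its fluxes are constant, no source of mass, momentum or energy is hidden there.
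\end{remark}

\begin{remark}
We do not prove that the profile is bounded, unique or stable, and we obtain no rate in (ii). For $\gamma<1$, a cold layer of very small mass can be many mean free paths thick, and our estimates do not exclude singularities of this type. Zhu \cite{Zhu} points out a related scaling obstruction for the time-dependent planar equation.
\end{remark}

\subsection{Applications to the compressible Euler limit}

Consider the equation with Knudsen number $\kappa>0$,
\begin{equation}\label{BE}
\partial_tF_\kappa+v\cdot\nabla_xF_\kappa=\frac1\kappa Q(F_\kappa,F_\kappa).
\end{equation}
Limits of \eqref{BE} towards flows with shocks of small amplitude are studied in \cite{Yu,CKK}. For a single planar shock, Theorem \ref{Thm1} removes the restriction on the amplitude.

\begin{theorem}\label{Thm2}
Let $B$ satisfy \eqref{B}. Take any two constant states of the monatomic Euler equations joined by an entropy shock on $\{x_1=ct\}$, and let $M^E(x_1-ct,v)$ be the corresponding local Maxwellian. Then \eqref{BE} has travelling wave solutions $F_\kappa(x_1-ct,v)>0$, in the sense of Definition \ref{def} in the frame of the shock, such that
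\[
\lim_{\kappa\to0}\int_{-L}^L\int\jv^k|F_\kappa-M^E|(y,v)\d v\d y=0\qquad\text{for all }L,k\ge0 .
\]
\end{theorem}

\subsection{Sketch of proofs}

The proof does not invert a linearized operator. It starts from two bounds which hold at any amplitude: $\int v_1^2F\d v$ is constant, and the total entropy production is finite. There are three main difficulties.

\emph{(I) Large velocities.} The energy flux is a third moment, while $\int v_1^2F\d v$ says nothing about $v_\perp$. Moreover, a particle of speed $s$ travels a distance of order $s^{1-\gamma}$ between collisions, so the range of a spatial weight must grow with $s$. The classical Povzner inequality \cite{P} has the good sign for a fast particle meeting a slow one, but not for two particles of comparable speeds. We construct a test function which also has the good sign when both velocities lie near the plane $\{v_1=0\}$. It is obtained by stacking many bumps on that plane, at widely separated angular scales. The remaining pairs are controlled by $\int v_1^2F\d v$. A correction along the axis $\{v_\perp=0\}$, together with axisymmetry, absorbs the singularity of $|w|^\gamma$ for all $\gamma>-3$. This is Lemma \ref{Lmm-Povzner}.

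\emph{(II) Large densities.} Where the density is large, most particles have small $v_1$. Other particles must then carry the energy flux, and their collisions with the dense part produce much entropy. This makes the density uniformly integrable (Lemma \ref{Lmm-density}).

\emph{(III) The end states.} For regularized kernels we solve a problem in a slab by a degree argument, and identify the upstream state through the entropy flux (Lemma \ref{Lmm-reg}). We cannot pass to the limit in the entropy flux when the regularization is removed. Instead we show that there are only boundedly many transition layers, and select one which goes from $M_-$ to $M_+$.

Several ingredients are borrowed. Degree theory on long intervals is a classical route to travelling fronts \cite{BNS}. The two starting bounds, and the use of entropy production against concentration at $v_1=0$, appear in the work of Arkeryd and Nouri on the slab \cite{AN}. Entropy flux inequalities were used in \cite{BGH} to constrain far fields. The smoothing effect of two successive collisions goes back to Carleman \cite{Car}; see also \cite{Ab}. The pointwise estimates of the gain term in Section \ref{Sec-reg} follow \cite{Car,Ar}, and its great-circle form is also used in \cite{Zhu}.

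\subsection{Organization of this paper}

Section \ref{Sec-Q} contains estimates of the collision operator, and Section \ref{Sec-slab} applies them in a slab. Theorems \ref{Thm1} and \ref{Thm2} are proved in Section \ref{Sec-main}. The proofs of Lemmas \ref{Lmm-Povzner} and \ref{Lmm-reg} are postponed to Sections \ref{Sec-Povzner} and \ref{Sec-reg}.

\section{Estimates of the collision operator}\label{Sec-Q}

For integers $n\ge1$ we introduce the kernels $B_n=\Phi_n(|w|)\,b_n$, where $b_n=\min(b,n)$ and
\[
\Phi_n(r)=n^{2-\gamma}r^2\ \ (r\le\tfrac1n),\qquad \Phi_n(r)=r^\gamma\ \ (\tfrac1n\le r\le n),\qquad \Phi_n(r)=n^{\gamma-1}r\ \ (r\ge n).
\]
We set $B_\infty=B$ and $\Phi_\infty(r)=r^\gamma$, and define $Q_n,\Q_n,D_n$ accordingly. Each $\Phi=\Phi_n$, $1\le n\le\infty$, satisfies
\begin{equation}\label{Phi}
\Phi(1)=1,\qquad r^{-\gamma}\Phi(r)\text{ is nondecreasing},\qquad r^{-2}\Phi(r)\text{ is nonincreasing},
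\end{equation}
and also $\Phi(r)\le r$ for $r\ge1$. Put $\tilde b=\min(b,1)$ and $\beta_0=\int\tilde b\d\sigma>0$. Then $B_n\ge B_0:=\min(|w|^2,|w|^{-3})\tilde b$ for all $n$. We write $D_0$ for the entropy production of $B_0$.

Throughout, $e=\max(|v|,|v_*|)$. We use three elementary facts. First,
\begin{equation}\label{Arch}
\text{under $\d\sigma$, each of $v_1'$, $v_{*1}'$ is uniformly distributed on an interval of length $|w|$.}
\end{equation}
Second, let $\|\cdot\|$ be the supremum norm on the ball with diameter $[v,v_*]$. Let $\langle\cdot\rangle_\theta$ be the mean over the circle of all $\sigma$ with a given angle $\theta\le\pi/2$. Then
\begin{equation}\label{Taylor}
|[\varphi]|\le C|w|^2\sin\theta\,\|\nabla^2\varphi\|,\qquad
|\langle[\varphi]\rangle_\theta|\le C|w|^2\sin^2\theta\,\inf_{\lambda\in\R}\|\nabla^2\varphi-\lambda I\| .
\end{equation}
Indeed, the first and second derivatives of $\sigma\mapsto\varphi'+\varphi'_*$ on $\Sp$ are bounded by $C|w|^2\|\nabla^2\varphi\|$. The linear term of its Taylor expansion has mean zero on circles, and $[\,|v|^2]=0$.

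Third, let $S$ be a set of collisions invariant under the involution $\iota:(v,v_*,\sigma)\mapsto(v',v'_*,w/|w|)$. Since $(y-z)\log(y/z)\ge4(\sqrt y-\sqrt z)^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_SB_n|ff_*-f'f'_*|\,|[\varphi]|\le 2D_n(f)^{1/2}\Big(\int_SB_nff_*[\varphi]^2\Big)^{1/2}.
\end{equation}

Fix $M_-$, and a closed ball $\N$ centred at $\J(M_-)$ and contained in the open set \eqref{range}. We call $f\ge0$ \emph{admissible} if it is axisymmetric, $\int\jv^4f\d v<\infty$ and $\J(f)\in\N$. We write $\rho=\int f\d v$ and $m_k=\int|v|^kf\d v$. An admissible $f$ has mean velocity $(j/\rho,0,0)$ and satisfies
\begin{equation}\label{lower}
\rho\ge j^2/P,\qquad m_3\ge2E .
\end{equation}
Constants may depend on $B$ and $\N$. Except in Section \ref{Sec-reg}, they do not depend on $n$.

\begin{lemma}[Anisotropic Povzner inequality]\label{Lmm-Povzner}
Let $K\ge16$, $q=1-\gamma$ and $\psi_X(s)=s^K(X+s^q)^{-2}$ for $X\ge1$. There are functions $\phi_X(v)$, even in $v_1$, and constants $c,C,n_0>0$ independent of $X$, such that
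\[
0\le\phi_X\le C\psi_X(|v|),\qquad |\partial_X\phi_X|\le \frac{C\psi_X(|v|)}{1+|v|^q},
\]
and such that, for $n_0\le n<\infty$ and every admissible $f$ with all moments finite,
\begin{equation}\label{Povzner}
\int Q_n(f,f)\,\phi_X\d v\le-c\rho\int(\Phi_n\psi_X)(|v|)\,f\d v+CX^{-2}.
\end{equation}
\end{lemma}

The proof is given in Section \ref{Sec-Povzner}. The next lemma bounds the density by the entropy production.

\begin{lemma}\label{Lmm-density}
Let $1\le n\le\infty$ and let $f$ be admissible. For every $\delta>0$,
\begin{equation}\label{density}
\rho+\rho m_3\le C_\delta+\delta\Big(D_n(f)+\rho\int_{|v|\ge1}|v|^4f\d v\Big).
\end{equation}
If $\gamma>-2$ and $0<\eps\le1$, then also
\begin{equation}\label{smallw}
\iint_{|w|\le\eps}\Phi_n(|w|)|w|^4ff_*\le C\eps^{\gamma+2}(\rho+D_n(f)).
\end{equation}
\end{lemma}

\begin{proof}
Let $N_s=\iint_{s\le|w|<2s}ff_*$. Let $S$ be the set of collisions with $s\le|w|<2s$ and $|v_1'|,|v_{*1}'|\ge\beta_0s/8$. By \eqref{Arch}, the last two conditions exclude a set of $\sigma$ of measure at most $\beta_0/2$. Hence
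\[
\int_S\tilde b\,ff_*\ge\frac{\beta_0}2N_s,\qquad
\int_S\tilde b\,f'f'_*\le\Big(\int_{|v_1|\ge\beta_0s/8}f\Big)^2\le C\min(\rho s^{-2},s^{-4}).
\]
We now use the classical inequality $y\le Lz+\frac2{\log L}(y-z)\log\frac yz$, valid for $L\ge2$. It gives
\begin{equation}\label{Ns}
N_s\le CL\min(\rho s^{-2},s^{-4})+\frac{CD_n(f)}{\Phi_n(s)\log L}.
\end{equation}
Taking $L=2$ and summing over dyadic $s\le\eps$ proves \eqref{smallw}.

To prove \eqref{density}, sum $s^3N_s$ over dyadic $s$, with $\eta<1$ and $R>2$. For $s\le\eta$ use $L=2$ and $\Phi_n(s)\ge s^2$. For $\eta<s<R$ use \eqref{Ns} with large $L$. For $s\ge R$ use $|w|\le2e$. We get
\[
\iint|w|^3ff_*\le C\eta(\rho+D_n)+C_{\eta,R}\Big(L+\frac{D_n}{\log L}\Big)+\frac CR\,\rho\int_{|v|\ge1}|v|^4f\d v .
\]
By Jensen's inequality and \eqref{lower},
\[
\rho+\rho m_3\le C\rho m_3\le C\iint|w|^3ff_*+Cj^3/\rho\le C\iint|w|^3ff_*+C .
\]
Now choose $\eta$ small, $R$ large, and finally $L$ large.
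\end{proof}

\begin{lemma}\label{Lmm-compact}
Let $f_m$ be admissible, with $\int\jv^4f_m\d v+D_0(f_m)$ bounded. Suppose that $f_m$ converges narrowly to a measure $\mu$. Then $\mu=f\d v$ with $f>0$ a.e., and
\[
D(f)\le\liminf D_{n_m}(f_m)\qquad\text{whenever }n_m\to\infty .
\]
If moreover $D_0(f_m)\to0$, then $f$ is a Maxwellian and $f_m\to f$ in $L^1$.
\end{lemma}

\begin{proof}
\emph{Step 1. Two successive collisions.} For finite measures $\mu_1,\mu_2$, let $\mu_1\circ\mu_2$ be the image of $\tilde b\,\mathbf 1_{v\ne v_*}\d\sigma\,\mu_1(\mathrm dv)\mu_2(\mathrm dv_*)$ under $v'$. For $z_1\ne z_2$, the measure $p_z=(\delta_{z_1}\circ\delta_{z_2})\circ\delta_{z_3}$ is the image of a bounded density on $\Sp\times\Sp$ under
\[
(\sigma_1,\sigma_2)\mapsto\tfrac12\big(y+z_3+|y-z_3|\sigma_2\big),\qquad y=\tfrac12\big(z_1+z_2+|z_1-z_2|\sigma_1\big).
\]
This map is a submersion unless $y=z_3$ or $\sigma_2+(y-z_3)/|y-z_3|$ is parallel to $\sigma_1$. The exceptional set is closed and null. Away from it the map depends smoothly on $z$, and the density depends continuously on $z$ in $L^1$. By the local normal form of submersions, $p_z\in L^1(\R^3)$, and $z\mapsto p_z$ is bounded and continuous from $\{z_1\ne z_2\}$ to $L^1$.

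\emph{Step 2. Absolute continuity.} The function $(y-z)\log(y/z)$ is convex and homogeneous of degree one. It therefore defines a vaguely lower semicontinuous functional of pairs of measures, which is infinite unless they are mutually absolutely continuous. Apply this on $\{v\ne v_*\}\times\Sp$ to $B_0f_mf_{m*}$ and its image under $\iota$. These measures converge vaguely, because integration in $\sigma$ against $B_0$ preserves continuity. It follows that $\pi=\tilde b\,\mathbf 1_{v\ne v_*}\d\sigma\,\mu\otimes\mu$ is equivalent to its image under $\iota$.

The flux of $\mu$ lies in $\N$. An axisymmetric point mass has $2jE=P^2$, so $\mu$ is not a point mass. Taking first marginals, we obtain $\mu\ll\mu\circ\mu\ll(\mu\circ\mu)\circ\mu$. By Step 1, $\mu=f\d v$.

The same semicontinuity gives $D_0(f)\le\liminf D_0(f_m)$. It also applies to $B_n$ on the set $\{1/n<|w|<n\}$, where $B_n\le B_{n_m}$ for large $m$. Letting $n\to\infty$ gives the bound on $D(f)$.

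\emph{Step 3. Equilibria and positivity.} Suppose that $h\ge0$, $0<\int\jv^2h\d v<\infty$ and $D_0(h)=0$. For a.e. $(y,r)$, the function $\omega\mapsto h(y+r\omega)h(y-r\omega)$ is an eigenfunction of the spherical convolution with $\tilde b$, with eigenvalue $\beta_0$. On spherical harmonics of degree $l\ge1$ the eigenvalue is $\int\tilde bP_l(\cos\theta)\d\sigma<\beta_0$. So this function is constant, and $hh_*=h'h'_*$ for a.e. $(v,v_*,\sigma)$. By Boltzmann's theorem (see \cite{V02}), $h$ is a Maxwellian.

Since $D_0(f)<\infty$, we can apply this to $h=\mathbf 1_{f>0}\exp(-|v|^2)$. Hence $f>0$ a.e. If $D_0(f_m)\to0$, we can also apply it to $h=f$.

\emph{Step 4. Strong convergence.} If $D_0(f_m)\to0$, then $\iiint\tilde b\,|f_mf_{m*}-f_m'f_{m*}'|\to0$. On $\{\eps\le|w|\le1/\eps\}$ this follows from the Cauchy--Schwarz inequality, and the rest is small by narrow convergence. Thus $f_m\circ f_m=\beta_0\rho_mf_m+o(1)$ in $L^1$, and
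\[
(\beta_0\rho_m)^2f_m=\int p_z\,f_m(z_1)f_m(z_2)f_m(z_3)\d z+o(1).
\]
By Step 1 and narrow convergence, the right-hand side converges in $L^1$.
\end{proof}

\section{Uniform estimates in a slab}\label{Sec-slab}

Let $n<\infty$, $I=[-\ell,\ell]$ with $\ell\ge1$, and $\alpha\in[0,1]$. We consider $v_1\partial_xF=Q_n(F,F)$ on $I\times\R^3$, with boundary conditions
\begin{equation}\label{BC}
\begin{aligned}
F(-\ell,v)&=M_-(v)&&(v_1>0),\\
F(\ell,v)&=\alpha F(\ell,-v_1,v_\perp)+(1-\alpha)M_-(v)&&(v_1<0).
\end{aligned}
\end{equation}
A \emph{regular slab solution} is an axisymmetric solution which is positive and Lipschitz in $x$ for each $v$ with $v_1\ne0$, and which has $\jv^kF$ bounded for every $k$. Its flux is constant.

For a Maxwellian $M$, put $h(F|M)=F\log(F/M)-F+M\ge0$. The $H$-theorem reads
\begin{equation}\label{Hthm}
\frac{\mathrm d}{\mathrm dx}\int v_1h(F|M)\d v=-D_n(F).
\end{equation}
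To justify it, integrate first in $x$ for fixed $v$. The loss term times $\log F$ is integrable, and the gain term times $\log F$ has an integrable positive part. The resulting identity shows that the latter is integrable too, so the usual symmetrization applies. From \eqref{BC} and \eqref{Hthm},
\begin{equation}\label{Hneg}
\H(F(x)):=\int v_1h(F|M_-)\d v\le\H(F(-\ell))\le0\qquad(x\in I).
\end{equation}

\begin{lemma}\label{Lmm-slab}
For each $k\ge3$ there are $n_0(k)$ and $C_k$, independent of $\ell$ and $\alpha$, with the following property. If $n\ge n_0(k)$, every regular slab solution with flux in $\N$ satisfies
\begin{equation}\label{unif}
\int_J(\rho+\rho m_k)\d x\le C_k\quad\text{for all unit intervals }J\subset I,
\end{equation}
together with $\int_ID_n(F)\d x\le C$ and $\sup_x\int v_1^2\jv^kF\d v\le C_k$.
\end{lemma}

\begin{proof}
\emph{Step 1. Entropy production.} Use \eqref{Hthm} with $M=M_{[1,0,1]}$, which is even in $v_1$. By convexity of $h$, the incoming entropy flux at $x=\ell$ is at most the outgoing one plus $\int_{v_1<0}|v_1|h(M_-|M)\d v$. Therefore
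\[
\int_ID_n(F)\d x\le\int|v_1|h(M_-|M)\d v .
\]

\emph{Step 2. Moments.} Apply Lemma \ref{Lmm-Povzner} with $K=k+13$ and $X=1+\delta|x-x_0|$, where $x_0$ is the centre of $J$ and $\delta\le1$. Write $s=|v|$ and $W=\Phi_n\psi_X$. Then
\[
|v_1\partial_x\phi_X|\le\frac{C\delta s\,\psi_X}{1+s^q}\le C\delta\big(\rho W+\rho^{-1}X^{-2}\big).
\]
For $s\ge1$ the last inequality follows from $s^{1-q}\le\Phi_n(s)$ and \eqref{lower}. For $1/\rho\le s\le1$ it follows from $s\le\rho s^2\le\rho\Phi_n(s)$. In the remaining case, $s\psi_X\le\rho^{-1}X^{-2}$. Fixing $\delta$ small, we obtain
\[
\frac{\mathrm d}{\mathrm dx}\int v_1\phi_XF\d v\le-\frac c2\rho\int WF\d v+CX^{-2}.
\]
Since $\phi_X\ge0$ is even in $v_1$, \eqref{BC} shows that $\int v_1\phi_XF\d v$ is at most $C$ at $x=-\ell$ and at least $-C$ at $x=\ell$. Hence $\int_I\rho\int WF\d v\d x\le C$.

On $J$ we have $W\ge s^{k+2}/9$ for $s\ge1$. Together with \eqref{density} and Step 1, this proves \eqref{unif}.

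\emph{Step 3. Fluxes of moments.} We may take $k$ even. Let $z(x)=\int v_1^2|v|^kF\d v$, so that $z'=\Q_n(F;v_1|v|^k)$. Note that $\Phi_n(|w|)|w|^4\le C(e+e^5)$. By \eqref{Taylor} and \eqref{CS},
\[
|z'|\le CD_n^{1/2}(\rho m_3+\rho m_{2k+3})^{1/2},\qquad z\le C\rho m_{k+2}.
\]
After increasing $n_0(k)$, both quantities have bounded integrals on unit intervals. So $z$ is bounded.
\end{proof}

These estimates lead to exact profiles for the regularized kernels.

\begin{lemma}\label{Lmm-reg}
For every sufficiently large finite $n$, the equation $v_1\partial_xF=Q_n(F,F)$ has a bounded axisymmetric solution $F_n\ge0$ on $\R\times\R^3$ with flux $\J(M_-)$, such that
\[
\lim_{x\to\pm\infty}\int\jv^3|F_n(x)-M_\pm|\d v=0,\qquad \int_\R D_n(F_n)\d x\le\Sigma:=j(\mathfrak s_+-\mathfrak s_-).
\]
It decays faster than any power of $|v|$, and it satisfies \eqref{unif} on all unit intervals whenever $n\ge n_0(k)$.
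\end{lemma}

The proof is given in Section \ref{Sec-reg}.

\section{Existence of shock profiles: Proof of Theorems \ref{Thm1} and \ref{Thm2}}\label{Sec-main}

For large $n\le\infty$, let $\mathcal S_n$ be the set of axisymmetric weak solutions for $B_n$ which have flux $\J(M_-)$ for a.e. $x$, satisfy $\int D_n\d x\le\Sigma$, and obey \eqref{unif} for all $k$ with $n\ge n_0(k)$. This set is invariant under translations in $x$, and $F_n\in\mathcal S_n$.

Since $M_-$ and $M_+$ are linearly independent, we can fix $\varphi_0\in C_c^\infty(\{v_1\ne0\})$ such that
\[
\Gamma(f)=\int v_1\varphi_0f\d v\qquad\text{satisfies}\qquad\Gamma(M_-)<0<\Gamma(M_+).
\]
For a weak solution, $x\mapsto\Gamma(F(x))$ has a continuous representative, which we always use.

\subsection{Compactness of weak solutions}

\begin{lemma}\label{Lmm-stab}
Let $G_m\in\mathcal S_{n_m}$ with $n_m\to\infty$, the value $n_m=\infty$ being allowed. Along a subsequence, $G_m(x)$ converges narrowly for a.e. $x$ to $F(x)$, where $F\in\mathcal S_\infty$ and $F>0$ a.e. Moreover, $\Gamma(G_m)\to\Gamma(F)$ locally uniformly.

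If $\int_JD_{n_m}(G_m)\d x\to0$ on a bounded interval $J$, then $F\equiv M_-$ or $F\equiv M_+$ on $J$, and $\jv^kG_m\to\jv^kF$ in $L^1(J\times\R^3)$ for every $k$.
\end{lemma}

\begin{proof}
\emph{Step 1. Convergence.} By \eqref{density} and \eqref{unif}, the quantities $\rho$ and $\rho m_3$ associated with $G_m$ are locally uniformly integrable in $x$. The same holds for $\rho m_k$, $k>3$ and $m$ large, because $m_k\le R^{k-3}m_3+R^{-1}m_{k+1}$.

If $\varphi\in C_c^\infty(\R^3\setminus\{0\})$, then $[\varphi]=0$ unless $e$ is bounded below. So \eqref{Taylor} and \eqref{CS} give
\[
\Big|\frac{\mathrm d}{\mathrm dx}\int v_1\varphi\,G_m\d v\Big|\le C_\varphi D_{n_m}^{1/2}(\rho m_5)^{1/2}.
\]
These functions of $x$ are therefore bounded and equicontinuous. Along a subsequence, $\int\varphi G_m\d v$ converges locally uniformly for all $\varphi\in C_c^\infty(\{v_1\ne0\})$.

We claim that, for every bounded interval $J$,
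\begin{equation}\label{noconc}
\lim_{\eta\to0}\limsup_m\int_J\int_{|v_1|\le\eta}G_m\d v\d x=0 .
\end{equation}
The set of $x\in J$ where $\int\jv^4G_m\d v+D_{n_m}(G_m)>\Lambda$ has measure at most $C/\Lambda$. By uniform integrability it carries little mass when $\Lambda$ is large. Outside this set, $\int_{|v_1|\le\eta}G_m\d v\to0$ uniformly as $\eta\to0$. Otherwise some narrow limit would charge the plane $\{v_1=0\}$, contrary to Lemma \ref{Lmm-compact}. This proves \eqref{noconc}.

It follows that $\int\varphi G_m\d v$ converges in $L^1_{\rm loc}$ for every continuous $\varphi$ of polynomial growth. After another extraction, $G_m(x)$ converges narrowly, with all its moments, for a.e. $x$. By Fatou's lemma and Lemma \ref{Lmm-compact}, the limit is a positive function $F(x,\cdot)$. It has flux $\J(M_-)$ and satisfies \eqref{unif} and $\int D(F)\d x\le\Sigma$.

\emph{Step 2. The equation.} Let $\varphi\in C_c^\infty(\R\times\Omega)$ and $S_\eps=\{|w|\le\eps\}\cup\{b>1/\eps\}$. By \eqref{Taylor},
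\[
\int_{S_\eps}B_{n_m}G_mG_{m*}[\varphi]^2\le o_\eps(1)\,(\rho+\rho m_5+D_{n_m}),
\]
where $o_\eps(1)\to0$ uniformly in $m$. Here we use $\int_{b>1/\eps}b\sin^2\theta\d\sigma\to0$. For small $|w|$ we use \eqref{smallw} if $\gamma>-2$. If $\gamma\le-2$, we use that $e$ is bounded below and that $\Phi_n(|w|)|w|^4\le|w|$ for $|w|\le1$.

By \eqref{CS}, the contribution of $S_\eps$ to $\int\Q_{n_m}(G_m;\varphi)\d x$ tends to zero with $\eps$, uniformly in $m$. The same bounds hold for $F$ and $B$, and they give the absolute integrability required in Definition \ref{def}.

For $n_m\ge1/\eps$, the complement of $S_\eps$ contributes
\[
\frac12\iint_{|w|>\eps}\Phi_{n_m}(|w|)\Big(\int_{b\le1/\eps}b\,[\varphi]\d\sigma\Big)G_mG_{m*}\d v_*\d v .
\]
The inner integral is bounded and continuous in $(v,v_*)$. So this expression converges for a.e. $x$ to the corresponding one for $F$. It is bounded by $C_\eps\rho m_3$, hence it converges in $L^1_{\rm loc}$. Therefore $F$ is a weak solution.

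\emph{Step 3. Vanishing entropy production.} Along a subsequence, $D_{n_m}(G_m(x))\to0$ for a.e. $x\in J$. By Lemma \ref{Lmm-compact}, $G_m(x)$ converges in $L^1$ to a Maxwellian with flux $\J(M_-)$, that is, to $M_-$ or $M_+$. Continuity of $\Gamma(F)$ forces the same choice throughout $J$. Uniform integrability and the moment bounds give convergence in the weighted norms.
\end{proof}

\subsection{Selection of a transition layer}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $Z_n=\{x:\Gamma(F_n(x))=0\}$, which is compact and nonempty. There is $d>0$ such that, for large $n$,
\[
\int_{z-1}^{z+1}D_n(F_n)\d x\ge d\qquad\text{for all }z\in Z_n .
\]
Otherwise Lemma \ref{Lmm-stab}, applied to translates, would give $\Gamma(M_-)=0$ or $\Gamma(M_+)=0$.

Choose a maximal subset $z_n^1<\dots<z_n^N$ of $Z_n$ with mutual distances at least $2$. Then $N\le\Sigma/d$. Along a subsequence, $N$ is constant, and each gap $z_n^{i+1}-z_n^i$ either stays bounded or tends to infinity. Call the gaps of the second kind, and the two outer half-lines, \emph{long}.

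At distance at least $2$ from the ends of a long gap, $\Gamma(F_n)$ has a constant sign. We may assume that this sign is independent of $n$. It is negative on the left half-line and positive on the right one. Hence some two consecutive long gaps carry the signs $-$ and $+$, in this order.

Translate one of the points $z_n^i$ between these two gaps to the origin, and apply Lemma \ref{Lmm-stab}. We obtain a positive $F\in\mathcal S_\infty$ and $L>0$ such that
\[
\Gamma(F(x))\le0\quad(x<-L),\qquad\Gamma(F(x))\ge0\quad(x>L).
\]
This gives (i) and the first part of (ii).

Now let $a_m\to\pm\infty$. The translates $F(\cdot+a_m)$ lie in $\mathcal S_\infty$, and their entropy production on $[0,1]$ tends to zero. By Lemma \ref{Lmm-stab}, every subsequence has a further subsequence converging strongly on $[0,1]$ to $M_-$ or $M_+$. The sign of $\Gamma$ identifies the limit as $M_\pm$. This proves (ii).

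In the setting of (iii), the integrals of the gain and loss terms over $\{|v|\ge\eta\}$ are at most $C_\eta\rho m_3$, which is locally integrable in $x$. Hence $v_1\partial_xF=Q(F,F)\in L^1_{\rm loc}(\{v\ne0\})$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
After a Galilean transformation and possibly a reflection, the shock is stationary, with states $M_-$ and $M_+$. Let $F$ be given by Theorem \ref{Thm1}, and put $F_\kappa(y,v)=F(y/\kappa,v)$. This solves \eqref{BE}, and
\[
\int_0^L\int\jv^k|F_\kappa-M_+|\d v\d y=\kappa\int_0^{L/\kappa}\int\jv^k|F-M_+|\d v\d x\longrightarrow0
\]
by (ii). The interval $[-L,0]$ is treated in the same way.
\end{proof}

\section{The anisotropic Povzner inequality: Proof of Lemma \ref{Lmm-Povzner}}\label{Sec-Povzner}

We write $\psi$ for both $\psi_X(s)$ and $\psi_X(|v|)$. Since $0\le q<4$, uniformly in $X>0$,
\begin{equation}\label{psi}
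K-8\le s\partial_s\psi/\psi\le K,\qquad |s^i\partial_s^i\psi|\le C_i\psi .
\end{equation}
Let $\Phi$ satisfy \eqref{Phi}. For an axisymmetric function $\phi$, define
\[
\A\phi(v,v_*)=\int b\,\langle[\phi]\rangle_\theta\d\sigma,\qquad
\K\phi(v,v_*)=\frac1{2\pi}\int_{-\pi}^\pi\Phi(|v-v_*^\vartheta|)\,\A\phi(v,v_*^\vartheta)\d\vartheta .
\]
Here $v_*^\vartheta$ is obtained by rotating $v_*$ about the first axis until its transverse part makes the angle $\vartheta$ with $v_\perp$. Below, $w$ denotes $v-v_*^\vartheta$ whenever $\vartheta$ appears. We have
\begin{equation}\label{ring}
|w|\ge(|v_\perp|+|v_{*\perp}|)\,|\sin(\vartheta/2)| .
\end{equation}

The function $\phi$ will depend linearly on $\psi$, by a rule which commutes with dilations. Both \eqref{Phi} and the family of functions $\psi$ are preserved by dilation and normalization. So in Steps 1--5 we assume
\[
|v|=1\ge|v_*|,\qquad\psi(1)=\Phi(1)=1 .
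\]
All relevant velocities then lie in the ball of radius $\sqrt2$. For $r\le2$ we have $\Phi(r)\le Cr^\gamma$, and for $1/2\le r\le2$ we have $\Phi(r)\ge c$. The constants are uniform in $\psi$ and $\Phi$. Put
\[
g(\xi)=(1-\xi^2)_+^4,\qquad\Theta(\vartheta)=|\sin(\vartheta/2)|^{\min(0,\gamma+2)} .
\]
The function $\Theta$ is integrable because $\gamma>-3$. We call a pair \emph{planar} if $v_1=v_{*1}=0$. By \eqref{Taylor} and \eqref{ring}, planar pairs satisfy
\begin{equation}\label{planar0}
\Phi(|w|)\,|\A\varphi|\le C\Theta(\vartheta)\|\nabla^2\varphi\| .
\end{equation}

\emph{Step 1. The radial part and its correction on the axis.} If $v_*=0$, then $|v'|=\cos\frac\theta2$ and $|v'_*|=\sin\frac\theta2$. By \eqref{psi},
\[
\A\psi(v,0)\le\int b\,\big(\cos^4\tfrac\theta2+\sin^4\tfrac\theta2-1\big)\d\sigma=-\bar b/2 .
\]
Write $\psi(v)=\chi(|v|^2)$, and set
\[
\phi_0(v)=2\,\ddot\chi(|v|^2)\,v_1^2\,|v_\perp|^2\,g\Big(\frac{|v_\perp|}{\eps_0|v|}\Big),
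\]
where dots denote derivatives. On the axis $\{v_\perp=0\}$,
\begin{equation}\label{axis}
\nabla^2(\psi+\phi_0)=(2\dot\chi+4v_1^2\ddot\chi)\,I .
\end{equation}
Uniformly in $\eps_0\le1$, we have $|\phi_0|\le C\eps_0^2\psi$ and $|\nabla^2\phi_0|\le C$. Hence $|\A\phi_0|\le C\int b\min(\eps_0^2,\sin^2\theta)\d\sigma$. Fix $\eps_0$ so small that $|\A\phi_0|\le\bar b/8$ and $|\phi_0|\le\psi/2$.

\emph{Step 2. One bump, for planar pairs.} For $0<\eps\le1/2$, define
\[
g_\eps(v)=g\Big(\frac{v_1}{\eps|v|}\Big),\qquad\beta(\eps)=\int b\min\Big(1,\frac{\sin^2\theta}{\eps^2}\Big)\d\sigma\ge\bar b .
\]
We claim that there is $c_1>0$ such that, for all small $\eps$,
\begin{equation}\label{bump1}
\K(\psi g_\eps)\le-c_1\beta(\eps)\qquad\text{for planar pairs.}
\end{equation}
For such pairs,
\[
[\psi g_\eps]=[\psi]-\psi(v')(1-g_\eps(v'))-\psi(v'_*)(1-g_\eps(v'_*)).
\]
Moreover $|v_1'|=|v_{*1}'|=\frac12|w|\sin\theta\,|\cos\tau|$, where $\tau$ is an azimuth of $\sigma$ about $w$. One of $|v'|,|v'_*|$ lies in $[2^{-1/2},2^{1/2}]$, and $1-g(\xi)\ge\min(1,\xi^2)$. So the last two terms contribute at most $-c\beta(\eps)$ to $\A(\psi g_\eps)$ when $|w|\ge1$. This condition holds for at least half of the angles $\vartheta$, and the two terms are always nonpositive. With \eqref{planar0} we get
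\[
\K(\psi g_\eps)\le C-c\beta(\eps).
\]
If $b$ is not integrable, then $\beta(\eps)\to\infty$, and \eqref{bump1} follows.

Suppose that $b$ is integrable, so that $\beta(\eps)\le\|b\|_1$. For $|w|\ge\lambda>0$, \eqref{Arch} gives
\[
\A(\psi g_\eps)\le C\int_{|v_1'|\le2\eps}b\d\sigma-\|b\|_1\le-\tfrac12\|b\|_1
\]
once $\eps$ is small in terms of $\lambda$. The angles with $|w|<\lambda$ contribute at most $C\int_{|\sin(\vartheta/2)|<\lambda}\Theta\d\vartheta$ to $\K(\psi g_\eps)$. Taking $\lambda$ small proves \eqref{bump1} in this case too.

\emph{Step 3. One bump, for $v_*=0$.} Let $\varpi(t)$ be the supremum of $\int_Sb\sin^2\theta\d\sigma$ over sets $S\subset\Sp$ of measure at most $t$. Then $\varpi(t)\to0$ as $t\to0$. We have $\psi(v')\le1$ and $\psi(v'_*)\le\sin^2\theta$. By \eqref{Arch},
\begin{equation}\label{bump2}
\A(\psi g_\eps)(v,0)\le L_\eps(v)+\varpi(2\eps),\qquad L_\eps(v):=\int b\,\langle g_\eps(v')-g_\eps(v)\rangle_\theta\d\sigma .
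\end{equation}
For fixed $\theta$, the direction of $v'$ runs uniformly over the circle of angular radius $\theta/2$ about $v$. Thus $L_\eps$ is continuous on $\Sp$, and it has three properties.
\begin{enumerate}
\item[(a)] $L_\eps\le C\beta(\eps)$ everywhere, by Taylor's formula.
\item[(b)] $L_\eps<0$ on $\{v_1=0\}$, where $g_\eps$ is maximal. Hence $L_\eps\le0$ on $\{|v_1|\le\zeta(\eps)\}$ for some $\zeta(\eps)\in(0,\eps)$.
\item[(c)] $L_\eps\le C\zeta^{-2}\varpi(2\eps)$ on $\{|v_1|\ge\zeta\}$, for any $\zeta\ge2\eps$. Indeed, on this set $g_\eps(v')\ne0$ forces $\theta\ge\zeta$ and $|v_1'|\le\eps$.
\end{enumerate}

\emph{Step 4. Stacking the bumps.} Put $\zeta_0=1$. Given $\zeta_{i-1}$, choose $\eps_i\le\zeta_{i-1}/2$ so small that \eqref{bump1} holds, that $\varpi(2\eps_i)\le2^{-i}$, and that $L_{\eps_i}\le2^{-i}$ on $\{|v_1|\ge\zeta_{i-1}\}$. Then set $\zeta_i=\zeta(\eps_i)$.

For each $v$ there is at most one $i$ with $\zeta_i<|v_1|<\zeta_{i-1}$. By \eqref{bump1}, \eqref{bump2} and (a)--(c), the function $\phi_1=\sum_{i=1}^N\psi g_{\eps_i}/\beta(\eps_i)$ satisfies
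\[
\A\phi_1(v,0)\le C_1,\qquad \K\phi_1\le-c_1N\quad\text{for planar pairs},
\]
where $C_1$ is independent of $N$. Define
\[
\phi=\phi_X=\psi+\phi_0+\frac{\bar b}{8C_1}\phi_1 .
\]
By Step 1 and \eqref{planar0}, we can fix $N$ so large that
\begin{equation}\label{signs}
\A\phi(v,0)\le-\bar b/4,\qquad\K\phi\le-1\quad\text{for planar pairs.}
\end{equation}
All parameters have now been fixed independently of $X$ and $\Phi$. The bounds on $\phi_X$ and $\partial_X\phi_X$ in the lemma follow from the explicit formula.

\emph{Step 5. General pairs.} The function $\phi$ is bounded in $C^3$ on the ball of radius $\sqrt2$. The bumps vanish near the axis, so by \eqref{axis} its Hessian is a multiple of $I$ on the axis. By \eqref{ring}, the ball with diameter $[v,v_*^\vartheta]$ lies within distance $C|w|/|\sin(\vartheta/2)|$ of a point of the axis. Therefore \eqref{Taylor} gives
\begin{equation}\label{major}
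\Phi(|w|)\,|\langle[\phi]\rangle_\theta|\le C\sin^2\theta\,|w|^{\gamma+2}\min\Big(1,\frac{|w|}{|\sin(\vartheta/2)|}\Big)\le C\sin^2\theta\;\Theta(\vartheta).
\end{equation}
In particular $|\K\phi|\le C$. Also, replacing $b$ by $b_n$ in the definition of $\K$ changes $\K\phi$ by at most $C\int(b-b_n)\sin^2\theta\d\sigma$, which tends to zero.

Next, $\Phi(|w|)\A\phi$ is uniformly Lipschitz in the two velocities on each set $\{|w|\ge\lambda\}$. To see this, map the pair to a fixed pair by a similarity, and apply \eqref{Taylor} and the $C^3$ bound. Near a planar pair, $|w|$ is small only for small $|\vartheta|$, and these angles contribute little by \eqref{major}. So the signs in \eqref{signs} persist nearby. That is, there are $\delta_0,c>0$ such that, with $b_n$ in place of $b$ and $n\ge n_0$,
\[
\K\phi\le-c\qquad\text{if}\quad|v_*|\le\delta_0\quad\text{or}\quad|v_1|+|v_{*1}|\le\delta_0 .
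\]

\emph{Step 6. Integration.} Undo the normalization, and put $W=\Phi_n\psi_X$ and $V(s)=W(s)/s^2$. Step 5 shows that, for $|v|\ge|v_*|$,
\[
\K\phi\le-cW(|v|)+CV(|v|)\,(v_1^2+v_{*1}^2)\,\mathbf 1_{|v_*|\ge\delta_0|v|}.
\]
Since $K\ge16$, the function $W(s)/s^4$ is nondecreasing. Also $V(|v|)\le CV(|v_*|)$ when $|v_*|\ge\delta_0|v|$. Hence, for all pairs and with a smaller $c$,
\[
\K\phi\le-c\big(W(|v|)+W(|v_*|)\big)+C\big(v_1^2V(|v_*|)+v_{*1}^2V(|v|)\big).
\]
As $f$ is axisymmetric,
\[
\int Q_n(f,f)\phi\d v=\frac12\iint\K\phi\,ff_*\le-c\rho\int Wf\d v+CP\int Vf\d v .
\]
Let $s_0^2=2CP/(c\rho)$, which is bounded by \eqref{lower}. The part of the last term with $|v|\ge s_0$ is absorbed by half of the first term. The rest is at most
\[
CP\rho\,V(s_0)\le C'W(s_0)/s_0^4\le C''X^{-2}.
\]
This proves \eqref{Povzner}. \qed

\section{Profiles for the regularized kernels: Proof of Lemma \ref{Lmm-reg}}\label{Sec-reg}

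We fix a large finite $n$ and omit it from the notation. Constants may depend on $n$, but not on $\ell$ or $\alpha$. Now $B\le C\min(|w|,|w|^2)$, and $Q(F,F)=Q^+(F,F)-\nu[F]F$, where $\nu[F]=\|b\|_1\int\Phi(|w|)F_*\d v_*$.

In the variables $z=v'-v$ and $z_*=v'_*-v$, Carleman's representation reads
\begin{equation}\label{Carleman}
Q^+(F,F)(v)=\iint\mathsf k(|z|,|z_*|)\,F(v+z)F(v+z_*)\,\delta(z\cdot z_*)\d z\d z_* ,
\end{equation}
where $\mathsf k=B/(\pi|w|)$ is bounded.

Let $\F$ be the operator of integration over great circles of $\Sp$. Its eigenvalues $2\pi P_l(0)$ tend to zero, so it is compact on $L^2(\Sp)$. In polar coordinates, \eqref{Carleman} gives, for $G,\tilde G\ge0$ and the associated bilinear gain term,
\begin{equation}\label{Funk}
Q^+(G,\tilde G)(v)\le C\,(Y_G,\F Y_{\tilde G})_{L^2(\Sp)},\qquad Y_G(\omega)=\int_0^\infty G(v+r\omega)\,r\d r .
\end{equation}
From $Y_G^2\le\|G\|_\infty\int_0^\infty G(v+r\omega)r^3\d r$, and by splitting the integral at a suitable radius, we get
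\begin{equation}\label{Y}
\|Y_G\|_2^2\le C\|G\|_\infty\int|v-z|G(z)\d z,\qquad\|Y_G\|_1\le C\|G\|_\infty^{1/3}\|G\|_1^{2/3}.
\end{equation}

\subsection{Pointwise a priori bounds}

We claim that every regular slab solution with flux in $\N$ satisfies
\begin{equation}\label{apriori}
\nu[F]\ge c_*\jv,\qquad\jv^{-1}\nu[F]+\jv^6Q^+(F,F)\le C_* .
\end{equation}

\emph{Step 1. The collision frequency.} For all $v$,
\[
0<2E-P^2/j\le\int v_{*1}|w|^2F_*\d v_*\le C\nu[F](v)^{1/2}\Big(\int v_{*1}^2(|w|^2+|w|^3)F_*\d v_*\Big)^{1/2}.
\]
By Lemma \ref{Lmm-slab}, $\nu[F]$ is bounded below for bounded $v$. For large $v$, use $\Phi(r)\ge c(r-1)$, Jensen's inequality and \eqref{lower}. This proves the first bound in \eqref{apriori}.

\emph{Step 2. Moments.} Let $R=1+\sup_x\int\jv^8F\d v$ and $\bar F(x,v_1)=\int\jv^8F\d v_\perp$. By \eqref{Arch}, for a.e. $v_1$,
\[
\int\jv^8Q^+\d v_\perp\le\Lambda(x):=C\iint\min(1,|w|)(1+e)^8FF_*\d v_*\d v .
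\]
We have $\Lambda\le CR^2$ and $\Lambda\le C\rho(m_1+m_9)$. Also $\rho m_1\le R^{2/3}\rho^{2/3}(\rho m_3)^{1/3}$. By \eqref{unif}, the integral of $\Lambda$ over any unit interval is at most $CR^{2/3}$.

Integrate along characteristics with damping $c_*$, first for $v_1>0$ and then for $v_1<0$. This gives
\[
\bar F\le C+C\min\big(R^2,R^{2/3}/|v_1|\big)\qquad(|v_1|\le1).
\]
The region $|v_1|\ge1$ is controlled by Lemma \ref{Lmm-slab}. Hence $R\le C+CR^{2/3}(1+\log R)$, and so $R\le C$.

\emph{Step 3. The supremum norm.} Let $G=\jv^7F$ and $A=1+\sup G$. Since $\jv\le\langle v'\rangle\langle v'_*\rangle$, we have $\jv^7Q^+(F,F)\le Q^+(G,G)$. Truncating the spectral expansion of $\F$ gives
\[
(Y,\F Y)\le\eps\|Y\|_2^2+C_\eps\|Y\|_1^2 .
\]
By \eqref{Funk}, \eqref{Y} and Step 2,
\[
\jv^7Q^+(F,F)\le C\eps A\jv+C_\eps A^{2/3}.
\]
Along characteristics, $F(x,v)$ is bounded by the larger of the values $M_-(\pm v_1,v_\perp)$ and $\sup_x(Q^+/\nu)(x,\pm v_1,v_\perp)$. Thus $A\le C+C\eps A+C_\eps A^{2/3}$. Taking $\eps$ small, we get $A\le C$, and \eqref{apriori} follows.

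\subsection{The degree argument}

Consider the Banach space of pairs $U=(\nu,S)$ of continuous axisymmetric functions on $I\times\R^3$, with norm $\|U\|=\sup(\jv^{-1}|\nu|+\jv^6|S|)$. Let $\mathcal C$ be the closed convex set defined by
\[
0\le S\le A_k\jv^{1-k}\qquad\text{for all integers }k\ge k_0,
\]
where $k_0$ and $A_k$ are chosen below.

For $U\in\mathcal C$ with $\nu\ge\frac12c_*\jv$ and $\|U\|\le2C_*$, let $G$ solve $v_1\partial_xG+\nu G=S$ with the boundary conditions \eqref{BC}. Define
\[
\mathcal T(\alpha,U)=\big(\nu[G],Q^+(G,G)\big).
\]
Fixed points of $\mathcal T(\alpha,\cdot)$ give regular slab solutions.

\emph{Step 1. Invariance.} We have $0<G\le A\jv^{-7}$, with $A$ independent of $k_0$ and $A_k$. If $A_k$ is large, also $G\le2c_*^{-1}A_k\jv^{-k}$. By \eqref{Carleman} and symmetry,
\[
Q^+(G,G)(v)\le C\int\frac{G(z)}{|z-v|}\int_{\Pi\cap\{|y|\ge|z|\}}G(y)\d y\d z,
\]
where $\Pi$ is the plane through $v$ orthogonal to $z-v$. In particular $Q^+(G,G)\le CA^2$.

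On the domain of integration, $|y|^2\ge\max(|v|^2-|z|^2,|v|^2/2)$. For any plane,
\[
\int_{\Pi\cap\{|y|\ge r\}}\langle y\rangle^{-k}\d y\le\frac{2\pi}{k-2}(1+r^2)^{1-k/2}.
\]
Splitting at $|z|=|v|/\sqrt k$, we obtain
\[
Q^+(G,G)\le AA_k\big(C/k+C_k\jv^{-4}\big)\jv^{1-k}.
\]
Fix $k_0$ large. Then $Q^+(G,G)\le A_k\jv^{1-k}$ outside a ball which does not depend on $A_k$. Taking $A_k$ large gives the same bound inside the ball. So $\mathcal T$ takes values in $\mathcal C$. We also take $A_k$ so large that $U_0=(\nu[M_-],Q^+(M_-,M_-))\in\mathcal C$.

\emph{Step 2. Compactness.} The equation gives
\begin{equation}\label{equi}
|G(x,v)-G(\tilde x,v)|\le C\jv^{-7}\min\big(1,\jv|x-\tilde x|/|v_1|\big).
\end{equation}
With \eqref{Funk} and \eqref{Y}, this shows that $Q^+(G,G)$ is equicontinuous in $x$, locally uniformly in $v$.

For equicontinuity in $v$, approximate $\mathsf k$ in $L^1_{\rm loc}$ by finite sums of products $\mathsf k_1(|z|)\mathsf k_2(|z_*|)$ with factors in $C_c(0,\infty)$. Then approximate $\F$ by its spectral truncations. Locally uniformly in $v$, this approximates $Q^+(G,G)$ by finite sums of products of convolutions of $G$ with fixed functions in $C_c(\R^3)$. These are equicontinuous.

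The function $\nu[G]$ is also locally equicontinuous, and it equals $c\,|v|\int G\d v+O(1)$. Large velocities in $Q^+$ are controlled by Step 1. Hence $\mathcal T$ is compact. It is continuous, because $G$ depends continuously on $(\alpha,U)$ in the norm $\sup\jv^7|G|$.

\emph{Step 3. The index.} Put $\|f\|_{(3)}=\int\jv^3|f|\d v$. Let $\delta>0$ be so small that $\|f-M_-\|_{(3)}\le\delta$ implies $\J(f)\in\N$. Define the relatively open set
\[
\mathcal O=\Big\{(\alpha,U)\in[0,1]\times\mathcal C:\ \inf\frac{\nu}{\jv}>\frac{c_*}2,\ \ \|U\|<2C_*,\ \ \|G(0)-M_-\|_{(3)}<\delta\Big\}.
\]
We use the fixed point index relative to $\mathcal C$, and its invariance under homotopies with varying domains \cite{Am}.

At $\alpha=1$ the wall is specular, so every solution has $j=0$. There is no fixed point in $\overline{\mathcal O}$, and the index is $0$.

At $\alpha=0$, consider $U=\lambda\mathcal T(0,U)+(1-\lambda)U_0$ for $0\le\lambda\le1$. The corresponding $G$ solves
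\[
v_1\partial_xG=\lambda Q(G,G)+(1-\lambda)\nu[M_-](M_--G).
\]
Consequently
\[
\frac{\mathrm d}{\mathrm dx}\H(G)=-\lambda D(G)-(1-\lambda)\int\nu[M_-](G-M_-)\log\frac G{M_-}\d v\le0 .
\]
On the other hand, \eqref{BC} gives $\H(G(-\ell))\le0\le\H(G(\ell))$. So both terms vanish, $\partial_xG=0$, and $G=M_-$. Thus $U=U_0$ is the only solution. By \eqref{apriori}, $(0,U_0)\in\mathcal O$, and the index is $1$.

It follows that $\mathcal T$ has a fixed point on the relative boundary of $\mathcal O$. By \eqref{apriori}, the first two inequalities defining $\mathcal O$ are strict there. For every $\ell\ge1$ we therefore have a regular slab solution $F^\ell$, for some $\alpha$, with
\[
\|F^\ell(0)-M_-\|_{(3)}=\delta .
\]

\subsection{Passage to the line and identification of the end states}

The bounds and the equicontinuity above are uniform in $\ell$. Along a sequence $\ell\to\infty$, the coefficients $\nu[F^\ell]$ and $Q^+(F^\ell,F^\ell)$ converge locally uniformly. By Duhamel's formula, $F^\ell$ converges pointwise on $\{v_1\ne0\}$ to a solution $F\le C_k\jv^{-k}$ on $\R\times\R^3$. It satisfies \eqref{unif} and \eqref{equi}, and $\|F(0)-M_-\|_{(3)}=\delta$. By dominated convergence, Fatou's lemma, \eqref{Hthm} and \eqref{Hneg},
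\begin{equation}\label{Hline}
\H(F(x))\le0,\qquad\int_x^{\tilde x}D(F)\d y\le\H(F(x))-\H(F(\tilde x))\quad(x<\tilde x).
\end{equation}
In particular the total entropy production is finite.

The same compactness applies to translates $F(\cdot+a_m)$ with $|a_m|\to\infty$. Their limits produce no entropy, so they are independent of $x$ and Maxwellian, with flux $\J(F)$. There are only two such Maxwellians. By continuity in $x$, $F(x)$ has limits $M^l$ as $x\to-\infty$ and $M^r$ as $x\to+\infty$, and $\H(F(x))$ converges accordingly.

We now use that $M_-$ is supersonic. On axisymmetric Maxwellians, $\H$ vanishes to second order at $M_-$. Put $\xi=(v_1-u_-,v_\perp)/\sqrt{T_-}$ and $p=a_0+a_1\xi_1+a_2(|\xi|^2-3)/\sqrt6$. The Hessian of $\H$ at $M_-$ is
\[
\int v_1p^2M_-\d v=\rho_-\Big(u_-|a|^2+2\sqrt{T_-}\,a_1\big(a_0+\sqrt{2/3}\,a_2\big)\Big).
\]
The form in parentheses has eigenvalues $u_-$ and $u_-\pm\sqrt{5T_-/3}$, which are all positive. So there is $\delta_1>0$ such that
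\begin{equation}\label{rigid}
\H(M)>0\qquad\text{for such Maxwellians with }0<\|M-M_-\|_{(3)}\le\delta_1 .
\end{equation}
We take $\delta\le\delta_1$ so small that the supersonic Maxwellian with flux $\J(F)$ is within distance $\delta_1$ of $M_-$.

Suppose that $M^l=M^r$. Then \eqref{Hline} gives $D(F)=0$, so $F\equiv M^l$. This Maxwellian is at distance $\delta$ from $M_-$ and has $\H\le0$, contrary to \eqref{rigid}. Hence $M^l\ne M^r$.

These two Maxwellians have the same flux, so $\H(M^l)-\H(M^r)$ equals the mass flux times $\mathfrak s(M^r)-\mathfrak s(M^l)$. This is nonnegative by \eqref{Hline}. Therefore $M^l$ is the supersonic one. Since $\H(M^l)\le0$, \eqref{rigid} forces $M^l=M_-$.

It follows that $\J(F)=\J(M_-)$ and $M^r=M_+$, and \eqref{Hline} gives $\int D(F)\d x\le\Sigma$. The proof of Lemma \ref{Lmm-reg} is complete. \qed

\end{document}
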